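\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{qsn}{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\Z{{\mathbb Z}} \def\Q{{\mathbb Q}} \def\R{{\mathbb R}}
\def\C{{\mathbb C}} \def\P{{\mathbb P}} \def\OO{{\mathcal O}}
\def\MM{{\mathcal M}} \def\EE{{\mathcal E}} \def\TM{{\mathfrak M}}
\def\one{{\mathbf 1}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\wt}{wt}

\title{Volume functions of complete linear series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
K\"uronya, Lozovanu and Maclean realized every continuous, homogeneous, log-concave function as the volume function of a non-complete linear series. They also showed that projective varieties have only countably many volume functions.

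We prove a realization theorem for complete series. Suppose that a smooth, strictly log-concave function on a compact convex set can be computed to $\ell$ binary places in space $o(\sqrt\ell)$. Then it is exactly the restriction of the volume function of a smooth projective variety to an affine subspace of the real N\'eron--Severi space. Examples include the Gaussian and $1/\Gamma$. Conversely, every volume function can be computed in space $O(\ell^2)$.
\end{abstract}

\maketitle

\section*{Introduction}

A Cartier divisor $D$ on an $n$-dimensional complex projective variety $X$ has volume
\[
\vol_X(D)=\lim_{k\to\infty}\frac{h^0(X,kD)}{k^n/n!}\ .
\]
This invariant extends to a homogeneous, locally Lipschitz function on $N^1(X)_\R$, which is log-concave on the big cone \cite{La}. On that cone it is of class $C^1$ \cite{BFJ,LM}, and even locally $C^{1,1}$ by work of Cao and Tosatti (see \cite{To}).

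Our knowledge of which functions occur rests largely on examples. The volume is piecewise polynomial on surfaces \cite{BKS}, and the polynomials that appear on nef cones are surveyed in \cite{Hu}. Cutkosky's projective bundles \cite{Cu} have produced algebraic formulas \cite{BKS}, logarithmic ones \cite{KLM}, and special values such as $\pi$ \cite{BN}. Filip, Lesieutre and Tosatti \cite{FLT} found volume functions that oscillate near the boundary of the big cone.

The general question was taken up by K\"uronya, Lozovanu and Maclean. They showed that every continuous, homogeneous, log-concave function is the volume function of a \emph{non-complete} multigraded series \cite[Theorem A]{KLM}. They also showed that complete series give only countably many functions \cite[Theorem B]{KLM}. A realization theorem for complete series therefore needs a further hypothesis. We show that a bound on the memory needed to compute the function is such a hypothesis, and that some bound of this kind is necessary.

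A function $g$ on an open set $U\subseteq\R^r$ is \emph{computable in space $S(\ell)$} if for each closed box $B\subseteq U$ there is a Turing machine with the following property. Given $\ell$ in unary and $x\in B\cap2^{-\ell}\Z^r$, it prints an integer within distance $1$ of $2^\ell g(x)$, using $O(S(\ell))$ cells of its work tape. The input is read-only, the output is write-only, and the running time is unrestricted. We call $g$ \emph{efficient} if it is $C^\infty$ and computable in space $o(\sqrt\ell)$.

Since volumes are homogeneous, we work on affine cross-sections of cones. We also allow finitely many arbitrary real parameters.

\begin{theoremA}
Let $K\subseteq\R^r$ be compact and convex, let $p\in\R^a$ with $a\geq0$, and let $h$ be a positive efficient function on a neighbourhood of $K\times\{p\}$. Put $f=h(\cdot,p)$, and assume that the Hessian of $\log f$ is negative definite on $K$. Then there exist a smooth projective variety $X$, an $\R$-divisor $D_0$, and integral divisors $D_1,\dots,D_r$ on $X$ such that
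\[
\vol_X(D_0+x_1D_1+\dots+x_rD_r)=f(x)\qquad\text{for all }x\in K.
\]
\end{theoremA}

The theorem applies to $e^{-|x|^2}$, to $\cos x$, to $x^{\sqrt2}$, and to all real polynomials, wherever they are positive and strictly log-concave. It also applies to $1/\Gamma(x)$. Thus the volume along a segment can be real analytic and yet satisfy no algebraic differential equation.

The core of the proof is a variety whose base loci carry out the computations of a given Turing machine. Blowing up a point converts each answer into an exact difference of volumes. We then add up infinitely many of these answers by integrating against the volume function of a Calabi--Yau threefold. A convexity argument turns the resulting sums into a single volume function.

In the opposite direction, we replace countability by an effective statement.

\begin{theoremB}
For every irreducible projective variety $X$, the function $\vol_X$, written in an integral basis of $N^1(X)_\R$, is computable in space $\ell^2$.
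\end{theoremB}

There are only countably many Turing machines, so this contains \cite[Theorem B]{KLM}. It also gives a partial converse to Theorem A: every positive $f$ satisfying its conclusion is log-concave and equals $h(\cdot,p)$ for some $h$ computable in space $\ell^2$.

The two theorems stop short of an exact classification. The space exponents $1/2$ and $2$ do not match, and smoothness and strictness are not necessary conditions. Moreover, our proof needs $D_0$ to be real, and it does not prescribe the dimension or the Picard number of $X$.

\section{Sums of volume functions}

Here we assemble the operations that can be performed on volume functions. Throughout, an \emph{affine} map has rational linear part and an arbitrary real constant term. A \emph{polyhedral set} is a bounded set defined by a Boolean combination of finitely many affine inequalities. We write $s_+=\max(s,0)$.

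A \emph{slice} is a function $x\mapsto\vol_X(\xi(x))$, where $X$ is smooth and projective and $\xi:\R^r\to N^1(X)_\R$ is affine. If $\alpha$ is affine, then $\alpha_+$ is a slice, realized on $\P^1$. By the K\"unneth formula, products and positive real multiples of slices are slices. The function $(z-x^2)_+$ is also a slice: on the square of an elliptic curve, the class with matrix $\left(\begin{smallmatrix}1&x\\x&z\end{smallmatrix}\right)$ has volume $2(z-x^2)_+$.

The first lemma is a variant of Cutkosky's construction \cite{Cu}.

\begin{lemma}\label{int}
Let $W(x,u)$ be a slice, with $u\in\R^e$. Let $\alpha_i,\beta_i,\gamma_k$ be affine functions of $x$, and let $\lambda_k\in\Z^e$ be finitely many distinct primitive vectors, each with at least two non-zero entries. Put
\[
\Pi(x)=\{u\mid\alpha_i(x)\leq u_i\leq\beta_i(x),\ \langle\lambda_k,u\rangle\geq\gamma_k(x)\text{ for all }i,k\}.
\]
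Then $\int_{\Pi(x)}W(x,u)\,du$ agrees with a slice on the set where $\alpha\leq\beta$.
\end{lemma}

\begin{proof}
Write $W=\vol_X(\xi(x)+\sum u_iL_i)$. After scaling, the $L_i$ are integral. Let $\pi:Y\to X$ be the fibre product of the bundles $\P(\OO\oplus\OO(L_i))$, with boundary divisors $Z_i^0,Z_i^\infty$. For integral data, the sections of $\pi^*\xi+\sum(\beta_iZ_i^\infty-\alpha_iZ_i^0)$ split under the torus into the spaces $H^0(X,\xi+\sum u_iL_i)$ with $\alpha\leq u\leq\beta$.

Each $\lambda_k$ defines a torus-invariant exceptional divisor $E_k$ over $Y$. The summand $u$ vanishes along it to order $\langle\lambda_k,u\rangle-m_k$, where $m_k=\min_{\alpha\leq u\leq\beta}\langle\lambda_k,u\rangle$ is linear in $(\alpha,\beta)$. On a smooth model containing all the $E_k$, subtract $\sum(\gamma_k-m_k)E_k$. As the $E_k$ are exceptional, this leaves exactly the summands with $u\in\Pi(x)$, whatever the signs of the coefficients. Passing to large multiples, the volume is a constant times the integral, as in \cite[\S2.1]{BN}. The case of real data follows by continuity.
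\end{proof}

Let $\MM$ be the class of finite sums of functions $\one_\Pi W$, with $\Pi$ polyhedral and $W$ a slice. It is closed under sums, products and positive multiples. It is also closed under integration in a variable $u$: cut $\Pi$ into graphs and bands $\alpha(x)<u<\beta(x)$, and apply Lemma~\ref{int}.

Call $g$ \emph{balanced} on a box $B$ if $(C\pm g)\one_B\in\MM$ for some constant $C$. This is the notion of a bounded element from real algebra \cite{Kr}. The identity
\[
2(C^2+gh)=(C+g)(C+h)+(C-g)(C-h)
\]
shows that the balanced functions form an $\R$-algebra. This algebra contains all piecewise polynomial functions with polyhedral pieces, and it is stable under affine substitutions. Furthermore,
\begin{equation}\label{against}
g(x,u)\text{ balanced on }B\times B'\ \Longrightarrow\ \int_{B'}g(x,u)W(u)\,du\text{ balanced on }B
\end{equation}
for every slice $W$. Note that $W$ itself need not be balanced.

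\begin{lemma}\label{power}
For $P\in\Q[x]$ and all large $k$, the function $P_+^k$ is balanced on every box.
\end{lemma}

\begin{proof}
Let $s=z-x^2$. Then $s_+^2$ is a slice, and for $s\geq-M$ we have
\[
(s+M)^2-s_+^2=2\int_{-M}^0(s-\tau)_+\,d\tau .
\]
Hence $s_+^2$ is balanced.

The lemma is clear for affine $P$. Every polynomial arises from an affine function by successive substitutions $z=\alpha^2$, with $\alpha$ affine in the remaining variables. Assume the lemma for $P(x,z)$ and put $G=P_+^k$. For large $k$, the derivatives $\partial_z^iG$ with $i\leq3$ are balanced. When $\alpha^2\leq M$, Taylor's formula gives
\[
G(x,\alpha^2)=\sum_{i=0}^2\frac{(\alpha^2-M)^i}{i!}\partial_z^iG(x,M)-\frac12\int_0^M\partial_z^3G(x,z)\,(z-\alpha^2)_+^2\,dz ,
\]
and this is balanced.
\end{proof}

To form infinite sums we need a slice with infinitely many walls. We take it from the Wehler threefold, whose volume function was studied in \cite{FLT}.

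\begin{lemma}\label{wehler}
There is a slice $V(x,t)$ that differs from $48\sum_{v\geq0}(x-vt)_+^3$ by a polynomial of degree at most $3$ on the region $0<t\leq1$, $0\leq x\leq\sqrt t$.
\end{lemma}

\begin{proof}
On a general hypersurface of type $(2,2,2,2)$ in $(\P^1)^4$, the class $(a,b,c,d)$ has cube $12(abc+abd+acd+bcd)$. It is nef if its entries are non-negative. The four covering involutions are isomorphisms in codimension one, so they preserve volumes. The first acts by
\[
(a,b,c,d)\mapsto(-a,\,b+2a,\,c+2a,\,d+2a),
\]
and the others act symmetrically \cite[\S3]{CO}. This map adds $-48a^3$ to the cube.

Let $V=\vol(-x,x+t,3,3)$. Up to exchanging the first two entries, the involution replaces $x$ by $x-t$, lowers the last two entries by $2x$, and adds $48x^3$ to the cube. Repeat this until $x\leq0$. The last entries drop by $2\sum(x-vt)_+\leq2x+x^2/t\leq3$ in total. So the final class is nef, and its cube is $V$.
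\end{proof}

\begin{proposition}\label{sum}
Let $P_1,\dots,P_p\in\Q[m^{\pm1},j_1,\dots,j_r,y]$, where $y$ is a tuple of variables. There are even integers $k,s_0$ with the following property. For every even $s\geq s_0$ and all compactly supported piecewise polynomials $b_1,\dots,b_p\in C^{k+1}(\R)$, the function
\[
y\longmapsto\sum_{m,j_1,\dots,j_r\geq1}m^{-s}(j_1\cdots j_r)^{-s_0}\prod_ib_i\big(P_i(m,j,y)\big)
\]
is balanced on every box.
\end{proposition}

It will be important that $s_0$ does not depend on the $b_i$.

\begin{proof}
Choose $c$ so that $Q_i=m^c(P_i-\tau_i)$ is a polynomial, where $\tau_i$ is a new variable. Then
\[
b_i(P_i)=\frac{m^{-ck}}{k!}\int(Q_i)_+^k\,b_i^{(k+1)}(\tau_i)\,d\tau_i .
\]
Include the $\tau_i$ in $y$, and put $v=(m,j)$ and $G(v,y)=\prod(Q_i)_+^k$. It suffices to find an even $k$ such that $\sum_vG(v,y)\prod v_i^{-a_i}$ is balanced for all large even $a_i$.

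For $x,t\in\R^{r+1}$ with all $t_i>0$, let
\[
\Theta(x,t,y)=G(x/t,y)\prod_it_i^{e_i}(x_i)_+^k(t_i-x_i^2)_+^k ,
\]
where $x/t$ is taken coordinatewise. For large $e_i$, this is a monomial times a product of functions $R_+^k$, with polynomials $R$ that do not depend on $k$ or the $e_i$. So if $k$ is large, $\prod_i\partial_{x_i}^4\Theta$ is balanced by Lemma~\ref{power}.

Integrate this function against $\prod V(x_i,t_i)$ over the unit cube. The result is balanced by \eqref{against}. By Lemma~\ref{wehler} and integration by parts, it equals
\[
288^{r+1}\sum_vG(v,y)\prod_i\int_0^{v_i^{-2}}t^{e_i}(v_it)^k(t-v_i^2t^2)^k\,dt .
\]
The last integral is a positive constant times $v_i^{-(2e_i+3k+2)}$.
\end{proof}

\section{Base loci and space-bounded computation}

We now make a volume function record the output of a Turing machine $\TM$. The inputs of $\TM$ are tuples $v=(v_1,\dots,v_a)$ of natural numbers in binary, and we write $m=v_1$. Fix a small $\varepsilon_0>0$ and a large $m_0$, both depending on $\TM$. Call $v$ \emph{admissible} if $m\geq m_0$, all $v_i\leq4m$, and $\TM$ halts on $v$ within $\varepsilon_0\sqrt{\log m}$ cells.

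For a prime divisor $E$, let $\sigma_E$ be the asymptotic order of vanishing along $E$. It is continuous, convex and homogeneous on the big cone. It vanishes at $\xi$ exactly when $E$ is not contained in the restricted base locus $\mathbf B_-(\xi)$, which is a countable union of subvarieties \cite{ELMNP}.

\begin{theorem}\label{base}
There exist a smooth projective variety $X$, a prime divisor $E\subseteq X$, an ample class $A$, and a polynomial map $D:\Q^a\to N^1(X)_\Q$ with the following properties for every admissible $v$. The class $D(v)-A$ is big. If $\TM$ accepts $v$, then $\sigma_E(D(v))\geq1$. If $\TM$ rejects $v$, then $\sigma_E(D(v))=0$.
\end{theorem}

We first record the consequence for volumes.

\begin{proposition}\label{probe}
Let $n=\dim X$, fix an integer $c>\deg D$, and put $N=m^c$. There are a slice $F(\xi,\tau)$ on $N^1(X)_\R\times\R$, homogeneous of degree $n$, and an open box $\mathfrak B\subseteq N^1(X)_\R$ such that
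\[
F(\xi,0)-F(\xi,\tau)=\begin{cases}\tau^n&\text{if $\TM$ rejects $v$,}\\0&\text{if $\TM$ accepts $v$,}\end{cases}
\]
whenever $v$ is admissible, $m$ is large, $\xi\in D(v)+\mathfrak B/N$ and $0\leq\tau\leq1/N$.
\end{proposition}

\begin{proof}
Choose $p\in E$ outside $\mathbf B_-(D(v))$ for all rejected admissible $v$. Let $F=\vol(\xi-\tau E_p)$ on the blow-up at $p$. Choose $A'$ very ample and $\mathfrak B$ so that $\mathfrak B-A'$ consists of ample classes. By continuity we may assume that $\xi=D(v)+\beta/N$ and $\tau$ are rational.

If $v$ is rejected, divisible multiples $k(\xi-A'/N)$ have a section that does not vanish at $p$. So $k\xi$ generates $(k/N)$-jets at $p$, and the volume drops by exactly $\tau^n$.

Suppose that $v$ is accepted. Fix $\varepsilon>0$ with $A-\varepsilon\mathfrak B$ ample, and put $\lambda=1/(1+\varepsilon N)$. Then $D(v)=(1-\lambda)\xi+\lambda(D(v)-\varepsilon\beta)$, and both classes on the right are big. Since $\sigma_E(\eta)=O(\|\eta\|)$, convexity gives $1\leq\sigma_E(\xi)+O(1/m)$. Thus $\sigma_E(\xi)\geq\tau$, and the condition at $p$ holds automatically.
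\end{proof}

The proof of Theorem~\ref{base} takes three lemmas. The first runs $\TM$ on a surface that depends on $v$.

\begin{lemma}\label{surface}
There are integers $0\leq\mu(v,j)\leq m$, indexed by $j\in[-m,m]^2\cap\Z^2$ and computable from $(v,j)$ in logarithmic space, with the following properties for admissible $v$.
\begin{enumerate}
\item If $v$ is rejected, then for each $n$ there is $g\in\C[y_1,y_2]$, not divisible by $y_2$, of degree at most $nm+O_v(1)$ in each variable, with $\mult_jg\geq n\mu(v,j)$ for all $j$.
\item If $v$ is accepted, then every $g$ of degree at most $n(m+1/m)$ in each variable with $\mult_jg\geq n(\mu(v,j)-1/m)$ for all $j$ has order at least $n/2$ along $y_2=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $S=\lfloor\frac14\sqrt{\log_2m}\rfloor$, $G=2^{4S}$, $M=2^{6S+5}$ and $s_*=M^{2S}$. For large $m$ we have $s_*\leq m/M^2$. We may assume that $\TM$ has a single accepting configuration. The configurations it reaches are coded by strings of $S$ bits. Define the successor map on all such strings, fixing those that are halting or invalid, or whose successor does not fit.

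We use Savitch's recursion \cite{Sa} as a circuit. For $0\leq i\leq S$, the gate $R_i(c,c')$ has level $2i$, and it is true if $c$ leads to $c'$ in $2^i$ steps. For $i\geq1$ its inputs are the gates $A_i(c,c'',c')$ of level $2i-1$, where $A_i(c,c'',c')$ is the conjunction of its inputs $R_{i-1}(c,c'')$ and $R_{i-1}(c'',c')$. The output is $R_S(\text{start},\text{accept})$.

Give each gate a threshold $\theta\leq2$. For an $A$-gate it is the number of its distinct inputs. For a true gate of level $0$ it is $0$, and for all other gates it is $1$. Since $\TM$ is deterministic, each gate has at most $\theta$ true inputs, and it is true precisely when it has $\theta$. For a gate $\gamma$ of level $l$, put
\[
s(\gamma)=M^{2S-l},\qquad\beta(\gamma)=\big((1-\theta)M-2G\big)s(\gamma).
\]

Consider the $2M$ lines $y_1=i$ and $y_2=i$ with $0\leq i<M$. Identify the $A$-gates with vertical lines and the $R$-gates with horizontal lines, all of index less than $G$, so that the output is $y_2=0$. Unused lines of index less than $G$ count as false gates of level $0$. A \emph{wire} is the crossing of a gate with one of its inputs.

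Let $\mu=0$ at wires, at points on no gate, and outside $[0,M)^2$. Let $\mu=2s_*$ at the other crossings of two gates. Over the remaining $M-G$ points of a gate $\gamma$, spread $m+\beta(\gamma)-2Gs_*$ as evenly as possible. Then add $2s_*$ in position $G+i$ whenever position $i$ is a wire. These last values lie between $s_*$ and $3m/(2M)$, and $\mu$ sums to $m+\beta(\gamma)$ along $\gamma$. Computing $\mu$ needs only single steps of $\TM$ and integer arithmetic, so it takes logarithmic space \cite{HAB}.

(1) Let $u=s$ on true gates and $u=0$ on all other lines. Let $U_1,U_2\leq Gs_*$ be the sums of $u$ in the two directions. At the crossing $j$ of lines $\gamma,\gamma'$, put $\mu'_j=(\mu-u(\gamma)-u(\gamma'))_+$; the truncation matters only at wires. On the blow-up of $\P^1\times\P^1$ at the $M^2$ crossings, consider
\[
P=(m-U_1,m-U_2)-\sum\mu'_jE_j .
\]
Since $\mu'_j\leq(2m-U_1-U_2)/M$, this class is a non-negative combination of the $E_j$ and the strict transforms of the lines. It is non-negative on the $E_j$ and on the lines that are not gates. For a gate $\gamma$ with $w\leq G$ wires and $i$ true inputs,
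\begin{align*}
P\cdot\gamma&=-\beta(\gamma)+(M-w)u(\gamma)-\sum_{\gamma'\text{ wired to }\gamma}u(\gamma')\\
&\geq\big((\theta-1-i)M+G\big)s(\gamma)+(M-G)u(\gamma)\geq0 .
\end{align*}
So $P$ is nef, and $nP+H$ is free for a fixed very ample $H$ and all $n$. Multiply a general section by the equations of the lines, raised to the powers $nu$. This gives $g$, because the output gate has $u=0$.

(2) Assume $g\neq0$, and now let $nu(\gamma)$ be its order along the gate $\gamma$. Divide by this power of the equation of $\gamma$, restrict to $\gamma$, and count zeros. There are at least $nu(\gamma')$ at a wire to $\gamma'$, and at least $n(\mu-1/m-u(\gamma))$ at every other crossing. Hence
\[
Mu(\gamma)\geq\beta(\gamma)-1+\sum_{\gamma'\text{ wired to }\gamma}u(\gamma').
\]
By induction, true gates of level $l$ satisfy $u\geq(1-\eta_l)s$, where $\eta_{-1}=0$ and $\eta_l=2\eta_{l-1}+3G/M$. Finally, $\eta_{2S}\leq3/16$ and the output has $s=1$.
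\end{proof}

Next we express $\mu$ through iterated counting and polynomials that do not depend on $v$.

\begin{lemma}\label{normal}
There are an integer $k\geq3$, distinct non-constant $P_1,\dots,P_p\in\Z[x_2,\dots,x_{k+2}]$, and polynomials $M_1,\dots,M_k,\theta_2,\dots,\theta_{k-1}\in\Z[v]$, positive at admissible $v$, with the following property. Put
\[
M_{k+1}=M_{k+2}=m,\qquad J_i=[-M_i,M_i]\cap\Z,\qquad J_{>i}=\prod_{l>i}J_l .
\]
Let $T_1\subseteq J_{>1}$ be the set where $|P_l|>M_1$ for all $l$. Define inductively
\[
c_i(j)=\#\{j_i\mid(j_i,j)\in T_{i-1}\}\quad(2\leq i\leq k,\ j\in J_{>i}),
\]
and $T_i=\{c_i=\theta_i\}$ for $2\leq i<k$. Then, for admissible $v$,
\[
M_i\geq|J_{>i}|\ \ (i\leq k),\qquad c_i\leq\theta_i\ \ (2\leq i<k),\qquad c_k=\mu(v,\cdot).
\]
\end{lemma}

\begin{proof}
We use a theorem of Nepomnja\v s\v ci\u\i\ \cite{Ne}, see also \cite[Chapter V, \S2]{HP}. It says that a relation on natural numbers that is decidable in logarithmic space is definable from $+$, $\times$ and $\leq$ with bounded quantifiers. Take $M_k=m^3$. On our range of inputs, the relation $1\leq j_k\leq\mu(v,j)$ is then given by a formula whose quantifiers run over $[0,L]$, where $L$ is a fixed power of $m$.

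Call a relation \emph{layered} if it is obtained from a finite system of polynomial inequalities by repeating the following step. Pass from $T(i,y)$ to ``exactly $\theta$ integers $i$ satisfy $T(i,y)$''. Here $\theta\in\{1,L+1\}$, and we require that there are never more than $\theta$ such $i$, all lying in $[0,L+1]$. Adding inequalities on the free variables preserves this class.

We claim that for each formula $\phi$, the relation ``$\sigma\in\{0,1\}$ is the truth value of $\phi$'' is layered. Suppose first that $\phi$ is a Boolean combination of inequalities $Q_l\geq0$. Introduce $\beta_l\in\{0,1\}$ with $(2\beta_l-1)(2Q_l+1)\geq0$, write $\sigma$ as a polynomial in the $\beta_l$, and eliminate each $\beta_l$ with $\theta=1$. Negation replaces $\sigma$ by $1-\sigma$.

It remains to treat $\exists i\,\neg\phi(i)$. Take the relation ``$\beta$ is the truth value of $\phi(i)$'', and add the inequalities
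\begin{gather*}
0\leq i\leq L,\qquad0\leq e\leq L+1,\qquad0\leq\sigma\leq1,\qquad(1-\beta)(i-e)\geq0,\\
\beta\big((i-e)^2-1\big)\geq0,\qquad(2\sigma-1)(2L+1-2e)\geq0 .
\end{gather*}
Eliminate $\beta,i,e$ in this order, with $\theta=1,L+1,1$. The only possible $e$ is the least $i$ at which $\phi$ fails, or $L+1$ if there is none. This proves the claim.

Setting $\sigma=1$, we find that $1\leq j_k\leq\mu(v,j)$ is layered. It remains to remove $v$ from the initial inequalities $Q_l\geq0$. Let $j_2,\dots,j_{k-1}$ be the eliminated variables in order of elimination, followed by new variables $z_a,\dots,z_0$ with $\theta=1$. As bounds $M_i$, take $m^6$ for $z_0$, then $m^{6e_l}+v_l$ for $z_l$, and then powers of $m$ exceeding $L$ for the eliminated variables. If the exponents grow fast enough, then $M_i\geq|J_{>i}|$.

Let $Z$ be $1$ plus the sum of the bounds for $z_0,\dots,z_a$. Substitute $v_i=z_i-z_0^{e_i}$ in each $Q_l$, and for a large constant $C$ put
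\[
P_l=(1+z_0+\dots+z_a)^{2C}+Q_l,\qquad M_1=Z^{2C}-1 .
\]
We have $|1+\sum z_i|\leq Z-1$ unless every $z_i$ is maximal, and $|Q_l|<Z^{2C-1}$ on $J_{>1}$. So $|P_l|>M_1$ holds exactly when every $z_i$ is maximal and the original inequality $Q_l\geq0$ holds.
\end{proof}

The counts $c_i$ will be read off from the degrees of polynomials vanishing on a grid, in the spirit of the ``lex game'' of \cite{FRR}. We need one interpolation lemma.

\begin{lemma}\label{monic}
Take finitely many points on $N$ distinct lines $\C\times\{y_l\}\subseteq\C\times\C^e$, with integer multiplicities $0\leq\mu_p\leq d/N$ whose sum on each line is at most the integer $d$. Then some polynomial $h(x,y)$ of total degree $d+N$, containing the monomial $x^{d+N}$, has at least these multiplicities.
\end{lemma}

\begin{proof}
Write $h=\sum x^{d+N-i}h_i(y)$ with $h_0=1$ and $\deg h_i\leq i$. For $|\kappa|<d/N$, the $\kappa$-th Taylor coefficient of $h$ at $y_l$ must be divisible by $\prod_p(x-x_p)^{(\mu_p-|\kappa|)_+}$, where $p$ runs over the points on that line. This product has degree at most $d-N|\kappa|$, since $(\mu_p-|\kappa|)_+\leq\mu_p(1-N|\kappa|/d)$.

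So the $\kappa$-th Taylor coefficients of the $h_i$ with $i\leq N(|\kappa|+1)$ may be arbitrary, and divisibility is then achieved by prescribing the later ones. Choose the $h_i$ in turn. At step $i$, only coefficients with $N(|\kappa|+1)<i$ are prescribed at the $N$ points, and polynomials of degree at most $i$ interpolate these.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{base}]
\emph{Step 1: numerical data.} Keep the notation of Lemma~\ref{normal}. Put $N_i=|J_i|$, $\theta_1=0$, $\theta_k=1$, and
\begin{gather*}
\delta_i=N_{i+1}\cdots N_k,\qquad\Delta=(p+1)\delta_0,\qquad t=k\Delta,\\
d_i=N_i\Delta+(\theta_i-1)\delta_{i-1},\qquad H=\prod_l(x_1-P_l).
\end{gather*}
Define functions $u_i$ on $J_{>i}$ by $u_0(j)=k\Delta-\delta_0\mult_jH$ and, for $1\leq i\leq k$,
\begin{equation}\label{rec}
u_i(j)=\max\Big\{(k-i)\Delta,\ \frac1{N_i}\Big(\sum_{j_i\in J_i}u_{i-1}(j_i,j)-d_i\Big)\Big\}.
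\end{equation}
The sum of $\mult H$ over $j_1\in J_1$ counts the $l$ with $|P_l|\leq M_1$. So Lemma~\ref{normal} and induction give
\[
u_i=(k-i)\Delta+\delta_i\one_{T_i}\quad(1\leq i<k),\qquad u_k=\mu(v,\cdot).
\]
In particular,
\begin{equation}\label{diff}
0\leq u_{i-1}(j_i,j)-u_i(j)\leq2\Delta\leq d_i/|J_{>i}| .
\end{equation}

Let $I_i=\{1,\dots,i\}$ for $i\leq k$, and $I_i=\{1,\dots,k,i\}$ for $i=k+1,k+2$. Let $\deg_i$ be the total degree in the variables indexed by $I_i$. Let $\wt f$ be the largest weight of a monomial of $f$, where
\[
\wt x^\kappa=\sum_{i\leq k}\deg_ix^\kappa-\kappa_{k+2}.
\]
All these degrees are additive on products. Put $e_i=d_1+\dots+d_i$ for $i\leq k$, $e_{k+1}=e_{k+2}=e_k+m$, and $e=e_1+\dots+e_k$. Finally, put
\[
\Omega=H^{\delta_0}\prod_{i=1}^{k+2}\prod_{j\in J_i}(x_i-j)^{t(M_i^2-j^2)},\qquad\gamma=2+\sum_{i\leq k}\deg_iH-\wt H .
\]
The integer $\gamma\geq2$ is independent of $v$, while $\deg_i\Omega$ and $\wt\Omega$ are polynomials in $v$.

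\emph{Step 2: the variety.} Let $\pi:\mathcal S\to\P^1$ be a rational elliptic surface with irreducible fibres, zero section $O$, and a nodal fibre over $0$. Since $R^1\pi_*\OO=\OO(-1)$, there is an extension
\[
0\to\OO\to\mathcal V\to\pi^*\OO(-1)\to0
\]
that splits on no fibre. Let $Y=\P(\mathcal V)$, and let $Z\subseteq Y$ be the divisor defined by $\OO\to\mathcal V$.

Over a small disc with coordinate $q$, Tate's uniformization presents the complement of the node by a coordinate $z\in\C^*$, with $z\sim qz$ for $q\neq0$. The flat affine bundle with monodromy $x\mapsto x+1$ is non-trivial on the nodal fibre. Its class thus generates $R^1\pi_*\OO$ near $0$, so it is isomorphic to $Y\setminus Z$ there. We obtain coordinates $(q,z,x)$ on $Y$, with $(z,x)\sim(qz,x+1)$ and $Z=\{x=\infty\}$. On the fibre $q=0$, both $z$ and $x$ are algebraic.

Let $Y'$ be the fibre product of $k+2$ copies of $Y$ over $\P^1$, and let $\Phi$ be the class of a fibre. The bundle $\OO(2O)$ has automorphy factor $(qz^2)^{-1}$. So, over the disc, the sections of $\sum(dZ_i+2TO_i)$ are the convergent series
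\[
F=\sum_{\nu\in\Z^{k+2},\ b\geq0}z^\nu q^bf_{\nu,b}(x),
\]
where the $f_{\nu,b}$ are polynomials of degree at most $d$ in each variable and
\begin{equation}\label{shift}
f_{\nu+2Tj,\ b+\langle\nu,j\rangle+T|j|^2}(x)=f_{\nu,b}(x+j)\qquad(j\in\Z^{k+2}).
\end{equation}

For the multiple $nD(v)$ we take $T=nt$, and we impose the following conditions on every non-zero coefficient $f=f_{\nu,b}$:
\begin{enumerate}
\item[(a)] $b+\ord_{x_i=0}f\geq ntM_i^2$ for all $i$;
\item[(b)] $b+\ord_{x_{i+1}=\dots=x_{k+2}=0}f\geq n(k-i)\Delta+nt\sum_{l>i}M_l^2$ for $0\leq i<k$;
\item[(c)] $b+\ord_{x_1=P_l}f\geq n\delta_0$ for all $l$;
\item[(d)] $\deg_if\leq n(\deg_i\Omega+e_i)$ for all $i$;
\item[(e)] $\wt f-\gamma b\leq n(\wt\Omega+e)$.
\end{enumerate}
Conditions (a)--(c) bound the order of $F$ along subvarieties of the fibre $q=0$. Condition (d) bounds its order along $\bigcap_{l\in I_i}Z_l$. Condition (e) concerns the monomial valuation with weight $\gamma$ on $q$, weight $k+1-i$ on $1/x_i$ for $i\leq k$, and weight $1$ on $x_{k+2}$. This valuation depends on $x_{k+2}$ only modulo $q$, so it is algebraic too.

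We thus have finitely many distinct divisorial valuations, none depending on $v$. Let $X\to Y'$ be a projective resolution on which they appear as prime divisors $E_\iota$, and let $E$ be the one for (e). With $d=\sum_i(\deg_i\Omega+e_i)$, put
\[
D(v)=\sum_i(dZ_i+2tO_i)+c\Phi-\sum_\iota a_\iota E_\iota ,
\]
where the $a_\iota\geq0$ are chosen so that the conditions on sections of $nD(v)$ are (a)--(e). Here
\[
\alpha=1+\sum a_\iota,\qquad c=(k+2)(d+2t)+\alpha+c_0,
\]
and $c_0\geq1$ is a constant for which $B=\sum(Z_i+2O_i)+c_0\Phi$ is big. All coefficients are polynomials in $v$.

The class $D(v)-B$ is effective. Indeed, $(d-1)\sum Z_i$ absorbs the horizontal terms $a_\iota E_\iota$, and $c-c_0$ times the fibre over $0$ absorbs the vertical ones. Take $A$ ample with $B-A$ big.

\emph{Step 3: rejected inputs.} In this step $v$ is fixed and $n\to\infty$. Take $g(x_{k+1},x_{k+2})$ from Lemma~\ref{surface}(1). By \eqref{rec}, \eqref{diff} and Lemma~\ref{monic}, there is a polynomial $h_i(x_i,\dots,x_{k+2})$ of total degree $nd_i+O(1)$, monic of that degree in $x_i$, with multiplicities at least $n(u_{i-1}-u_i)$ on $J_{>i-1}$. Then $h_{i+1}\cdots h_kg$ has multiplicities at least $nu_i$ on $J_{>i}$. Put
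\[
f=\Omega^nh_1\cdots h_k\,g,\qquad F=\sum_{j\in\Z^{k+2}}z^{2ntj}q^{nt|j|^2}f(x+j).
\]
This series satisfies \eqref{shift}, and the linear factors of $\Omega$ give (a).

Condition (b) follows from the stated multiplicities and the factors of $\Omega$ when $(j_{i+1},\dots,j_{k+2})\in J_{>i}$. Otherwise it follows from $\sum_{l>i}\max(M_l^2,j_l^2)\geq1+\sum_{l>i}M_l^2$ and $t=k\Delta$. Condition (c) follows from the factor $H^{n\delta_0}$ when $j=0$, and from $t\geq\delta_0$ otherwise.

Condition (d) holds up to $O(1)$. For $j=0$, condition (e) is an equality up to $O(1)$. For $j\neq0$, we use $\sum_{i\leq k}\deg_i\Omega-\wt\Omega=(\gamma-2)\delta_0+tm^2$ to get
\begin{align*}
\wt f(x+j)&\leq\sum_{i\leq k}\deg_if-nt(m^2-j_{k+2}^2)\\
&\leq n(\wt\Omega+e)+\gamma nt|j|^2+O(1).
\end{align*}
Hence, for a multiple $D'$ of $\sum Z_i$ independent of $n$, the series $F$ is a local section of $nD(v)+D'$ with order $O(1)$ along $E$.

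To make it global, let $\EE_l$ be the direct image of $\OO_Y(lZ+2ntO)$ on $\P^1$. Then
\[
\EE_l/\EE_{l-1}\cong\big(\OO\oplus\OO(-2)\oplus\OO(-3)\oplus\dots\oplus\OO(-2nt)\big)(-l).
\]
Let $\EE$ be the sum of the bundles $\bigotimes_i\EE_{\kappa_i}$ over the $\kappa$ allowed by the degree bounds (d) for $nD(v)+D'$. Its sections satisfy these bounds, and $F$ is a germ of $\EE$. Also, $\EE$ is an iterated extension of line bundles of degree at least $-n(k+2)(d+2t)-O(1)$. So $H^1(\EE(nc-n\alpha))=0$ for large $n$, and some global section of $\EE(nc)$ agrees with $F$ modulo $q^{n\alpha}$.

This is a section of $nD(v)+D'$, again of order $O(1)$ along $E$. By continuity, $\sigma_E(D(v))=0$.

\emph{Step 4: accepted inputs.} Let a non-zero section of $nD(v)$ have order $\omega$ along $E$. Some non-zero coefficient $f=f_{\nu,b}$ then has $\wt f=n(\wt\Omega+e)+\gamma b-\omega$. By \eqref{shift}, (a) and (c), the expression
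\[
f'=f\cdot H^{b-n\delta_0}\prod_{i=1}^{k+2}\prod_{j\in J_i}(x_i-j)^{b+\nu_ij-nt(M_i^2-j^2)}
\]
is a polynomial. Apply (b) to the translates \eqref{shift} and subtract the orders of the factors. The terms in $\nu$ and the quadratic terms cancel, leaving non-negative multiples of $b$. We find that $\mult_jf'\geq nu_0(j)$ on $J_{>0}$. Similarly, for $1\leq i<k$ and $j\in J_{>i}$, the order of $f'$ along $\C^i\times\{j\}$ is at least $n(k-i)\Delta$.

Let $\Gamma=H\prod_i\prod_{j\in J_i}(x_i-j)$ and $\Lambda=\deg\Gamma$. Since each $J_i$ is symmetric,
\[
\deg_if'\leq ne_i+b\deg_i\Gamma,\qquad\wt f'=ne-\omega+b(\gamma+\wt\Gamma).
\]
Now $\gamma+\wt\Gamma=1+\sum_{i\leq k}\deg_i\Gamma$ and $\wt f'\leq\sum_{i\leq k}\deg_if'$, so $b\leq\omega$. Therefore $\deg_if'\leq ne_i+\Lambda\omega$. A monomial $x^\kappa$ of $f'$ of largest weight satisfies
\[
\sum_{i\leq k}(ne_i+\Lambda\omega-\deg_ix^\kappa)+\kappa_{k+2}\leq\eta,\qquad\text{where }\eta=(k\Lambda+1)\omega ,
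\]
and every summand is non-negative.

Let $g_i\neq0$ be the coefficient of $x_1^{\kappa_1}\cdots x_i^{\kappa_i}$ in $f'$, with $g_0=f'$. Then $g_{i-1}$ has degree at most $nd_i+\eta$ in $x_i$. Moreover, $g_k$ has degree at most $nm+\eta$ in each variable, and order at most $\eta$ along $x_{k+2}=0$.

We claim that $\mult_jg_i\geq nu_i(j)-i\eta$ on $J_{>i}$. This holds for $i=0$. For $i\geq1$, let $w$ be the order of $g_{i-1}$ along the line $\C\times\{j\}$. Then $\mult_jg_i\geq w\geq n(k-i)\Delta$. Counting the zeros of a non-zero Taylor coefficient of order $w$ along this line gives
\[
\sum_{j_i\in J_i}\big(\mult_{(j_i,j)}g_{i-1}-w\big)\leq nd_i+\eta .
\]
The claim follows from \eqref{rec} by induction.

If $k\eta\leq n/m$, then Lemma~\ref{surface}(2) applies to $g_k$ and gives $\eta\geq n/2$, a contradiction. Hence $\sigma_E(D(v))\geq1/(km(k\Lambda+1))$. Multiplying $D(v)$ by the polynomial $km(k\Lambda+1)$ finishes the proof.
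\end{proof}

\section{Realization of log-concave functions}

We now prove Theorem A. Efficient functions are closed under sums, products, $\exp$ and $\log$. Indeed, iterated sums, iterated products and quotients of integers take logarithmic space \cite{HAB}, and the $O(\ell)$ intermediate digits can be recomputed on demand. Difference quotients show that derivatives of efficient functions are efficient as well.

\begin{theorem}\label{bal}
An efficient function $g$ is balanced on every closed box in its domain.
\end{theorem}

\begin{proof}
After covering by small dyadic cubes and rescaling, we may assume that the box is $[1,2]^r$. Let $s$ be an even integer, to be chosen later. Let $B\in C^{s-2}$ be the tensor product B-spline of order $s$ supported on $[0,s]^r$. We use three standard facts \cite{dB}.
\begin{itemize}
\item The integer translates of $B$ are linearly independent.
\item There is a relation $B(x)=\sum_{i\in[0,s]^r}\beta_iB(2x-i)$.
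\item There are finitely many $\lambda_i$ such that $P(x)=\sum_j\sum_i\lambda_iP(i+j)B(x-j)$ for all polynomials $P$ of degree less than $s$.
\end{itemize}
The $\beta_i$ and $\lambda_i$ are rational and can be computed from $s$.

Let $m$ be a large power of $2$, and let $\tilde g_m(i)\in m^{-s}\Z$ be the computed approximation to $g(i/m)$. For $j\in[m-s,2m]^r\cap\Z^r$, put
\[
c_{m,j}=\sum_i\lambda_i\tilde g_m(i+j),\qquad w_{m,j}=m^s\Big(c_{m,j}-\sum_{j'}\beta_{j-2j'}c_{m/2,j'}\Big).
\]
With exact values in place of approximations, the bracket vanishes on polynomials of degree less than $s$. So the $w_{m,j}$ are bounded, by Taylor's theorem. Their denominators are bounded too, so for fixed $s$ they take finitely many values. The splines $\sum_jc_{m,j}B(mx-j)$ converge uniformly to $g$. Telescoping gives
\begin{equation}\label{expansion}
g(x)=(\text{a piecewise polynomial})+\sum_{m,j}w_{m,j}\,m^{-s}B(mx-j).
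\end{equation}

Let $\TM$ take the input $v=(m,j,s,w)$, where $w$ is the code of a rational number. It rejects if $m$ is a power of $2$, $j\in[m-s,2m]^r$, and $w$ codes $w_{m,j}$. Otherwise it accepts. This one machine serves all $s$. For fixed $s,w$ and $0\leq j_i\leq4m$, it uses space $o(\sqrt{\log m})$, so $v$ is admissible for large $m$. By \eqref{expansion}, it suffices to find $s$ such that, for each $w$, the function
\begin{equation}\label{digits}
\sum_{(m,j)\,:\ v\text{ rejected}}m^{-s}B(mx-j)
\end{equation}
is balanced. Finitely many terms do not affect this.

Take $X,D,F,\mathfrak B,n$ and $N=m^c$ from Proposition~\ref{probe}, and let $\rho$ be the Picard number of $X$. Apply Proposition~\ref{sum}, with $y=(x,\xi,\tau,s,w)$, to the Laurent polynomials
\[
mx_i-j_i,\qquad j_i/m,\qquad\text{the coordinates of }N^2\xi-ND(v),\qquad N^2\tau .
\]
It yields $k$ and $s_0$, both independent of $s$. Now fix an even $s\geq k+3$ with
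\[
s'=s-rs_0-2c(n+\rho+1)\geq s_0 .
\]
Use the exponent $s'$, and the following functions $b_i$ for the four groups above:
\begin{itemize}
\item the factors of $B$;
\item a function equal to $u^{s_0}$ on $[\frac12,2]$;
\item functions whose product is supported in $\mathfrak B$ and has integral $1$;
\item a function $b$ supported in $[0,1]$ with $\int b=0$ and $\int u^nb(u)\,du=-1$.
\end{itemize}

Integrate the resulting balanced function against $F(\xi,\tau)$ over $[-1,1]^{\rho+1}$. For large $m$, this cube contains the support of the $(m,j)$-term in $(\xi,\tau)$. By homogeneity and Proposition~\ref{probe}, the last two groups contribute $N^{-2(n+\rho+1)}$ if $v$ is rejected, and $0$ if it is accepted. The second group contributes $\prod(j_i/m)^{s_0}$. So the integral is \eqref{digits}, up to finitely many multiples of B-splines. It is balanced by \eqref{against}.
\end{proof}

\begin{lemma}\label{pos}
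If $w$ is efficient near a compact polyhedral set $\Pi$ and positive on $\Pi$, then $\one_\Pi w\in\MM$.
\end{lemma}

\begin{proof}
By compactness, we may work on a small box around a point of $\Pi$. By Theorem~\ref{bal}, there is an integer $C$ with $C+\partial_iw\in\MM$ on this box for all $i$. Shrink the box until $w(a)>C\sum(u_i-a_i)$ on it, where $a$ is its lowest corner. Then
\begin{align*}
w(u)={}&\Big(w(a)-C\sum_i(u_i-a_i)\Big)\\
&+\sum_i\int_{a_i}^{u_i}(C+\partial_iw)(u_1,\dots,u_{i-1},\tau,a_{i+1},\dots,a_r)\,d\tau ,
\end{align*}
and each term lies in $\MM$.
\end{proof}

The next step passes from sums of slices to a single slice.

\begin{proposition}\label{convex}
Let $\varphi$ be efficient near a compact convex set $K\subseteq\R^r$, with positive definite Hessian on $K$. Then $\lambda-\varphi$ agrees with a slice on $K$ for every large real $\lambda$.
\end{proposition}

\begin{proof}
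In this proof, $\rho$ and $\rho_i$ denote non-negative functions that are maxima of finitely many affine functions. We first show that, up to an additive constant, $\varphi$ is on $K$ a finite sum of convolutions $\rho^2*w$ with $w\in\MM$.

Choose rational polytopes $K_1,K_2$ with $K\subseteq\operatorname{int}K_1$ and $K_1\subseteq\operatorname{int}K_2$, such that the hypotheses hold on $K_2$. The function $E=(\min_ix_i)_+$ is a fundamental solution of $L=\partial_1\cdots\partial_r(\partial_1+\dots+\partial_r)$. For a large integer $M$, put
\begin{gather*}
\rho_1=\max(0,M-x_1,\dots,M-x_r),\qquad\rho_2=\max(\rho_1,M),\\
G_+=\rho_1^2+(\rho_2+1)^2,\qquad G_-=(\rho_1+1)^2+\rho_2^2 .
\end{gather*}
Then $G_+-G_-=2E$ on $K-K_1$.

Take cut-off functions $\chi_1,\chi_2\in C^{r+1}$ that are finite sums of B-splines on a fine rational grid. We require that $\chi_1=1$ on $K$, that $\chi_1$ is supported in $K_1$, and that $\chi_2=1$ on $K_1$. B-splines are iterated convolutions of indicator functions of boxes, so they lie in $\MM$. The function $G=(G_++G_-)*\chi_2$ is piecewise polynomial with rational data, and of class $C^{r+1}$.

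For small rational $\delta>0$ and large rational $C$, the function $\Psi=\varphi-\delta G+C$ is positive on $K_2$ and has a convex square root there. Choose first a narrow B-spline $\beta\in C^{r+1}$ of integral $1$, and then $\rho$ uniformly close to $\sqrt\Psi$ on $K_2$, both with rational data. In this way $\psi=\Psi-\rho^2*\beta$ becomes as small as we like in $C^{r+1}(K_1)$. So we may assume that $w=\frac12L(\chi_1\psi)$ satisfies $|w|<\delta$.

The function $w$ is supported in $K_1$, and it agrees with an efficient function on each cell of a polyhedral subdivision of $K_1$. By Lemma~\ref{pos}, $\delta\chi_2\pm w\in\MM$. On $K$ we have $\psi=2E*w$, and therefore
\[
\varphi+C=\rho^2*\beta+G_+*(\delta\chi_2+w)+G_-*(\delta\chi_2-w),
\]
as required.

Expanding and renumbering, we get
\[
\varphi(x)+C=\sum_ic_i\int_{\Pi_i}\rho_i(x-u_i)^2\,W_i(u_i)\,du_i ,
\]
with real $c_i>0$, convex polytopes $\Pi_i$, and slices $W_i$ of integral $1$ over $\Pi_i$. Take an integer $N$ so large that $b_i=N/(2c_i)$ exceeds $\rho_i$ on $K-\Pi_i$. The mean of $N\max(\rho_i,T_i)$ over $T_i\in[0,b_i]$ is $c_i\rho_i^2$ plus a constant. Put
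\[
R(x,u,T)=N\sum_i\max\big(\rho_i(x-u_i),T_i\big).
\]
For large $\lambda'$, integrate $\prod W_i(u_i)$ over the polytope
\[
\{(u,T,\tau)\mid u_i\in\Pi_i,\ 0\leq T_i\leq b_i,\ R(x,u,T)\leq\tau\leq\lambda'\}.
\]
The result is $(\lambda'-C'-\varphi(x))\prod b_i$, with $C'$ independent of $\lambda'$.

It remains to check that Lemma~\ref{int} applies. The polytope lies in a box independent of $x\in K$. For each affine piece of $R$, the gradient in $u$ determines the gradient in $x$. So among inequalities with the same normal direction, one implies the others for all $x$. Also, inequalities in a single coordinate do not involve $x$, and they can be absorbed into the box.
\end{proof}

\begin{proof}[Proof of Theorem A]
For a large integer $C$, the logarithm of $h(x,y)e^{-C|y|^2}$ has negative definite Hessian on $K\times\{p\}$. Once this function is realized, we substitute $y=p$ and multiply by a constant. So we may assume that $f$ itself is efficient.

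With a new large integer $C$, consider the efficient function
\[
\varphi(x,\varepsilon)=\frac{1-f(x)^\varepsilon}{\varepsilon}+C\varepsilon^2=C\varepsilon^2-\sum_{i\geq1}\frac{\varepsilon^{i-1}(\log f(x))^i}{i!}.
\]
Its Hessian is positive definite on $K\times\{0\}$, and hence on $K\times[0,\varepsilon_1]$ for some $\varepsilon_1>0$. Apply Proposition~\ref{convex} with $\lambda=N+C/N^2$ for a large integer $N$, and substitute $\varepsilon=1/N$. This shows that $Nf^{1/N}$ agrees with a slice on $K$. Taking the $N$-th power and rescaling, so does $f$.

Finally, multiply the class by an integer to make $D_1,\dots,D_r$ integral, and remove the resulting constant with a factor $\P^1$.
\end{proof}

\section{Computability of volume functions}

To prove Theorem B, we approximate the volume by a single $h^0$ with an explicit error, and then compute that number by linear algebra. The first part makes the argument of Demailly, Ein and Lazarsfeld \cite{DEL} quantitative.

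\begin{proof}[Proof of Theorem B]
Pulling back to a resolution, we may assume that $X$ is smooth. We may also assume that $n=\dim X\geq2$. Let $A$ be very ample. Choose a sufficiently ample $G$ with two properties. First, $\OO(D+G-A)\otimes\mathcal J(\|D\|)$ is globally generated for every big $D$ \cite[\S11.2]{La}. Second, the Okounkov body $\Delta(G)$ for a fixed flag contains a unit cube.

For any $D'$, the body $\Delta(D'+G)$ contains $h^0(D')$ distinct integer translates of this cube. Hence $n!\,h^0(D')\leq\vol(D'+G)$ by \cite{LM}.

Let $D$ be big, and let $M$ be the free divisor determined by $\OO(D+G)\otimes\mathcal J(\|D\|)$ on a log resolution. By subadditivity, the sections of $kD$ vanish along $\mathcal J(\|D\|)^k$. So $e=(M^n)$ satisfies $\vol(D)\leq e\leq\vol(D+G)$. The map given by $M$ is birational, because $M-A$ is free. A general projection of its image is a hypersurface of degree $e$, whose Hilbert function gives $n!\,h^0(kM)\geq e(k-e)^n$ for $k\geq e$. Thus, for all $D$ and $k\geq\vol(D+G)$,
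\[
\vol(D)\big(k-\vol(D+G)\big)^n\leq n!\,h^0\big(k(D+G)\big)\leq\vol\big(k(D+G)+G\big).
\]
Let $\xi=\sum x_iD_i$ range over a box, where the $D_i$ are the given basis and $x_i\in2^{-\ell}\Z$. Put $m=2^{\ell+\ell_0}$, $D=m\xi$ and $k=m^{n+1}$. Since the volume is locally Lipschitz,
\[
\vol(\xi)=\frac{n!\,h^0(k(D+G))}{(km)^n}+O(1/m).
\]
For a suitable constant $\ell_0$, it therefore suffices to compute this $h^0$.

Fix a projectively normal embedding, with ideal $I$ and hyperplane class $H$, such that the classes $H\pm D_i$ and $H-G$ contain distinct prime divisors $E_j$. Then $k(D+G)\sim aH-\sum m_jE_j$ with $0\leq m_j\leq a=2^{O(\ell)}$. Fix forms $e_j$ vanishing simply along $E_j$, and forms $u_j$ not vanishing on $E_j$ with $\operatorname{div}u_j\geq\operatorname{div}e_j-E_j$. A form $s$ of degree $a$ has order at least $m_j$ along $E_j$ if and only if
\[
u_j^{m_j}s\in I+(e_j^{m_j}).
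\]
So $h^0$ is determined by the ranks of a few matrices of size $2^{O(\ell)}$. Their entries are coefficients of powers of fixed forms, and they lie in a fixed finite extension of a field $\Q(t_1,\dots,t_b)$.

Restrict scalars and clear denominators to get entries in $\Z[t]$. Then substitute $t_i=2^{m^{c_i}}$, with constants $c_i$ growing so fast that non-zero minors stay non-zero. We obtain integer matrices of total length $2^{O(\ell)}$. By repeated squaring, they are produced by $O(\ell)$ successive operations, each of which takes space $O(\ell)$. The rank of an integer matrix of length $L$ can be found in space $O(\log^2L)$ \cite{ABO}. Altogether we use space $O(\ell^2)$.
\end{proof}

\begin{remark}
The bound in Theorem B cannot be lowered to $o(\sqrt\ell)$. Let $\TM$ decide a language that needs linear space, and give it words of length $l$ together with $m=2^{Cl^2}$. By Proposition~\ref{probe}, the answer can be read from $O(l^2)$ binary places of two values of one volume function. The same padding shows that evaluating the volume function of a suitable fixed variety is PSPACE-hard.
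\end{remark}

\section{Examples of transcendental volume functions}

The usual power series show that $e^{-|x|^2}$ and $\cos x$ are computable in logarithmic space. So is $x^y$ for $x>0$, and so is a polynomial viewed as a function of its variables and its coefficients. Theorem A therefore realizes the Gaussian on any compact convex set, and $\cos x$ on compact subintervals of $(-\pi/2,\pi/2)$. Using parameters, it realizes $x^\alpha$ on $[1,2]$ for every real $\alpha>0$. It also realizes every real polynomial that is positive on $K$ and whose logarithm has negative definite Hessian there.

On compact subsets of $(0,\infty)$, truncating Euler's integral at $N$ gives
\[
\Gamma(x)=N^x\sum_{i=0}^{10N}\frac{(-N)^i}{i!\,(x+i)}+O(2^{-N}).
\]
Hence $\Gamma$ is efficient. Since $(\log\Gamma)''>0$, there are $X$, $D_0$ and $D_1$ with
\[
\vol_X(D_0+xD_1)=\frac1{\Gamma(x)}\qquad(1\leq x\leq2).
\]
By H\"older's theorem, this analytic function satisfies no algebraic differential equation.

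Even for these explicit functions, our divisor $D_0$ is real, because it absorbs the integrals of auxiliary volume functions that enter through \eqref{against}. The exponent $1/2$ comes from Lemma~\ref{surface}, where a computation in space $S$ requires multiplicities with about $S^2$ digits. We do not know whether either restriction is needed.

\begin{qsn}
Does Theorem A hold for smooth functions computable in linear space? Can $D_0$ be chosen rational when there are no parameters?
\end{qsn}

\begin{thebibliography}{ELMNP}

\bibitem[ABO]{ABO} E. Allender, R. Beals, M. Ogihara, \emph{The complexity of matrix rank and feasible systems of linear equations}, Comput. Complexity \textbf{8} (1999), 99--126.

\bibitem[BKS]{BKS} Th. Bauer, A. K\"uronya, T. Szemberg, \emph{Zariski chambers, volumes, and stable base loci}, J. Reine Angew. Math. \textbf{576} (2004), 209--233.

\bibitem[dB]{dB} C. de Boor, \emph{A Practical Guide to Splines}, Springer, 1978.

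\bibitem[BN]{BN} C. Borntr\"ager, M. Nickel, \emph{Algebraic volumes of divisors}, arXiv:1611.10116.

\bibitem[BFJ]{BFJ} S. Boucksom, C. Favre, M. Jonsson, \emph{Differentiability of volumes of divisors and a problem of Teissier}, J. Algebraic Geom. \textbf{18} (2009), 279--308.

\bibitem[CO]{CO} S. Cantat, K. Oguiso, \emph{Birational automorphism groups and the movable cone theorem for Calabi--Yau manifolds of Wehler type via universal Coxeter groups}, arXiv:1107.5862.

\bibitem[Cu]{Cu} S. D. Cutkosky, \emph{Zariski decomposition of divisors on algebraic varieties}, Duke Math. J. \textbf{53} (1986), 149--156.

\bibitem[DEL]{DEL} J.-P. Demailly, L. Ein, R. Lazarsfeld, \emph{A subadditivity property of multiplier ideals}, Michigan Math. J. \textbf{48} (2000), 137--156.

\bibitem[ELMNP]{ELMNP} L. Ein, R. Lazarsfeld, M. Musta\c t\u a, M. Nakamaye, M. Popa, \emph{Asymptotic invariants of base loci}, Ann. Inst. Fourier \textbf{56} (2006), 1701--1734.

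\bibitem[FRR]{FRR} B. Felszeghy, B. R\'ath, L. R\'onyai, \emph{The lex game and some applications}, J. Symbolic Comput. \textbf{41} (2006), 663--681.

\bibitem[FLT]{FLT} S. Filip, J. Lesieutre, V. Tosatti, \emph{The volume of a divisor and cusp excursions of geodesics in hyperbolic manifolds}, arXiv:2312.01012.

\bibitem[HP]{HP} P. H\'ajek, P. Pudl\'ak, \emph{Metamathematics of First-Order Arithmetic}, Springer, 1993.

\bibitem[HAB]{HAB} W. Hesse, E. Allender, D. A. M. Barrington, \emph{Uniform constant-depth threshold circuits for division and iterated multiplication}, J. Comput. System Sci. \textbf{65} (2002), 695--716.

\bibitem[Hu]{Hu} J. Huh, \emph{Volume polynomials}, arXiv:2601.13249.

\bibitem[Kr]{Kr} J.-L. Krivine, \emph{Anneaux pr\'eordonn\'es}, J. Analyse Math. \textbf{12} (1964), 307--326.

\bibitem[KLM]{KLM} A. K\"uronya, V. Lozovanu, C. Maclean, \emph{Volume functions of linear series}, arXiv:1008.3986.

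\bibitem[La]{La} R. Lazarsfeld, \emph{Positivity in Algebraic Geometry I--II}, Springer, 2004.

\bibitem[LM]{LM} R. Lazarsfeld, M. Musta\c t\u a, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009), 783--835.

\bibitem[Ne]{Ne} V. A. Nepomnja\v s\v ci\u\i, \emph{Rudimentary predicates and Turing calculations}, Soviet Math. Dokl. \textbf{11} (1970), 1462--1465.

\bibitem[Sa]{Sa} W. Savitch, \emph{Relationships between nondeterministic and deterministic tape complexities}, J. Comput. System Sci. \textbf{4} (1970), 177--192.

\bibitem[To]{To} V. Tosatti, \emph{Transcendental Morse inequality on K\"ahler manifolds}, arXiv:2608.30153.

\end{thebibliography}
\end{document}
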